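\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defini}[teo]{Definition}
\newtheorem{exe}[teo]{Example}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bL}{{\mathbf L}}
\newcommand{\bA}{{\mathbf A}}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\newcommand{\Fk}{\mathfrak{k}}
\newcommand{\Fp}{\mathfrak{p}}
\newcommand{\Fq}{\mathfrak{q}}
\newcommand{\Fs}{\mathfrak{s}}
\newcommand{\Ft}{\mathfrak{t}}
\newcommand{\Fb}{\mathfrak{b}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
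\newcommand{\lto}{\longrightarrow}
\newcommand{\ol}{\overline}

\title[Ax-Lindemann theorem for real analytic sets]{Ax-Lindemann theorem for real analytic sets and arbitrary discrete groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an Ax-Lindemann theorem and an Ax-Schanuel theorem for real analytic subsets of $\Gamma\backslash G/K$, where $\Gamma$ is any discrete subgroup of a real algebraic group $G$. As a consequence, the hyperbolic Ax-Lindemann theorem holds for all closed complex analytic subsets of a Shimura variety, algebraic or not.
\end{abstract}

\maketitle

\section{Introduction.}

The Pila-Zannier approach to the Andr\'e-Oort conjecture rests on the following property of the uniformising map $\pi\colon X\lto S$ of a connected Shimura variety. After Pila's work on products of modular curves \cite{Pi}, it was proved by Ullmo and Yafaev for compact $S$ \cite{UY}, by Pila and Tsimerman for $\mathcal A_g$ \cite{PT}, and by Klingler, Ullmo and Yafaev in general \cite{KUY}.

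\begin{teo}\label{known}
If $V\subset S$ is an algebraic subvariety, then every maximal irreducible algebraic subvariety of $\pi^{-1}V$ is weakly special.
\end{teo}

The theorem has been extended to mixed Shimura varieties \cite{Gao} and to non-arithmetic ball quotients \cite{Mok,BU}. It has also been strengthened to Ax-Schanuel theorems for Shimura varieties \cite{MPT}, variations of Hodge structure \cite{BT} and algebraic flat connections \cite{BCFN}. In all these results $V$ is a complex algebraic variety.

Less is known about other closed sets $V$. The topological closure of $\pi(Y)$ has been determined when $Y$ is complex and totally geodesic \cite{UY2}, and recently by Labourie and Mozes when $Y$ is complex algebraic and $S$ is a compact ball quotient \cite{LM}. On the real side, Zeghib \cite{Ze} studied subanalytic sets invariant under algebraic Anosov flows.

In this paper we allow $V$ to be any real analytic set. The space $X$ need not be hermitian or even symmetric, and the discrete group need not be arithmetic or of finite covolume.

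Let us fix the notations. Linear algebraic groups are written in boldface, and the corresponding italic letter denotes the neutral component of the group of real points. Let $\bG$ be a linear algebraic group over $\RR$, let $K\subset G$ be a compact subgroup and let $\Gamma\subset G$ be a discrete subgroup. We put
$$
X=G/K,\qquad \pi\colon X\lto S=\Gamma\backslash X .
$$
Then $X$ is a Nash manifold (Nash means analytic and semi-algebraic). A subset $V\subset S$ is \emph{real analytic} if $\pi^{-1}V$ is closed and is locally the zero set of a real analytic function. We call a semi-algebraic set \emph{irreducible} if it is the image of a connected Nash manifold by a Nash map. Every semi-algebraic set is a finite union of irreducible ones.

\begin{defini}
For subsets $Y,F$ of $X$, let $\Gamma(Y,F)=\{\gamma\in\Gamma:\gamma Y\cap F\neq\emptyset\}$. We say that $Y$ is \emph{proper modulo} a subgroup $\Delta\subset\Gamma$ if, for every compact $F$, the set $\Gamma(Y,F)$ is contained in finitely many cosets $\gamma\Delta$.
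\end{defini}

When $S$ is compact, this says that $Y$ stays at bounded distance from an orbit of $\Delta$. Our main result is the following.

\begin{teo}\label{main}
Let $V\subset S$ be real analytic and let $Y\subset\pi^{-1}V$ be an irreducible semi-algebraic set. There is a closed connected subgroup $H$ of $G$ such that $\Gamma H$ is closed, $Y$ is proper modulo $\Gamma\cap H$, and
$$
HY\subset\pi^{-1}V .
$$
If $V$ is compact, then $\Gamma\cap H$ is a cocompact lattice in $H$ and there is a compact set $B\subset X$ such that $Y\subset HB\subset\pi^{-1}V$.
\end{teo}

Thus the semi-algebraic subsets of $\pi^{-1}V$ are accounted for by families of closed orbits. Families are needed because a small sphere in $X$ is semi-algebraic and has real analytic image. The theorem remains true for quasianalytic sets and fails for zero sets of $C^\infty$ functions (theorem \ref{general} and example \ref{lam}).

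For arithmetic groups we can say what $H$ is. The last step involves the conjecture on the algebraic independence of logarithms:
\begin{itemize}
\item[(L)] Logarithms of algebraic numbers which are linearly independent over $\QQ$ are algebraically independent.
\end{itemize}

\begin{teo}\label{arith}
Suppose in addition that $\bG$ is defined over $\QQ$ and that $\Gamma\subset\bG(\QQ)$ is arithmetic. Let $\bQ=\bQ_Y$ be the smallest connected $\QQ$-subgroup such that $Y$ is proper modulo $\Gamma\cap Q$.

(a) In theorem \ref{main} one can choose $H$ such that $[Q,Q]\subset H\subset Q$ and such that $\Gamma\cap H$ is a lattice in $H$, Zariski dense in $\bQ$.

(b) One can choose $H=Q$ if $\bQ$ has no non-trivial torus as a quotient, and in all cases if {\rm (L)} holds.

(c) If {\rm (L)} holds, then $Y$ lies in a closed semi-algebraic subset of $\pi^{-1}V$ whose distinct $\Gamma$-translates form a locally finite family.
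\end{teo}

The conclusion of (c) is false for some non-arithmetic cocompact lattices. For arithmetic ones it implies a case of the four exponentials conjecture, so some input from transcendence theory is unavoidable (example \ref{four}). Statement (L) follows from Schanuel's conjecture, of which a proof, not yet refereed, was announced by OpenAI in December 2026 (see \cite{La}, remark 1). We do not rely on this announcement, and (L) is used nowhere outside theorem \ref{arith} (b) and (c).

Returning to Shimura varieties, we obtain theorem \ref{known} without the assumption that $V$ is algebraic.

\begin{teo}\label{shimura}
Let $S$ be a connected Shimura variety and let $V$ be a closed complex analytic subset of $S$. The maximal irreducible algebraic subvarieties of $\pi^{-1}V$ are the components of the preimages of the maximal weakly special subvarieties contained in $V$.
\end{teo}

For instance, when $S=Y(1)^n=\CC^n$ the set $V$ may be defined by entire functions of arbitrary growth. Theorem \ref{known} is not used in the proof.

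Our last result is of Ax-Schanuel type. We call $W\subset X\times S$ a \emph{mixed set} if it is the common zero set of a family of finite sums $\sum p_i(x)f_i(s)$, with $p_i$ Nash on $X$ and $f_i$ real analytic on $S$.

\begin{teo}\label{AS}
Let $\Gamma$ be any discrete subgroup of $G$ and let $W$ be a mixed set. Let $U\subset X$ be a connected immersed analytic submanifold such that $(u,\pi(u))\in W$ for all $u\in U$. There is a connected Lie subgroup $H$ of $G$ such that $U$ is proper modulo $\Gamma\cap H$ and
$$
\dim W\geq\dim U+\dim Hu\qquad\text{for all }u\in U .
$$
In particular, suppose that $X$ is the symmetric space of a semisimple $\QQ$-group, that $\Gamma$ is arithmetic and cocompact, and that $\dim W<\dim U+\dim X$. Then $U$ stays at bounded distance from a totally geodesic subspace $X'\subsetneq X$ with compact image in $S$.
\end{teo}

This is the real analytic counterpart of the theorem of Mok, Pila and Tsimerman \cite{MPT}. It does not contain their theorem, which has a stronger hypothesis and a more precise conclusion.

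We now describe the proofs. As in \cite{UY}, we consider the set $\Sigma$ of $g\in G$ such that $gY\subset\pi^{-1}V$. We do not count lattice points on $\Sigma$. Instead we note that $\Sigma$ has the same germ, up to translation, at all points of $\Gamma$. The points with this germ form a manifold which is locally a coset of a Lie subgroup $H$, and o-minimality bounds the number of cosets. For semi-abelian varieties, Peterzil and Starchenko \cite{PS} had already seen that the Pila-Wilkie theorem can be replaced by elementary o-minimality. This argument takes up sections \ref{omin} to \ref{stab}, and theorem \ref{arith} is proved in section \ref{s.arith}.

Theorem \ref{shimura} is deduced in sections \ref{curves} and \ref{end}. There we use the rescaling method of Mok and Chan-Mok \cite{Mok,CM} and the non-divergence theorem of Kleinbock and Margulis \cite{KM}. In section \ref{atyp} we prove theorem \ref{AS}. The group $H$ is constructed by the argument of Ax \cite{Ax} and of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, and an o-minimal finiteness argument then takes the place of differential Galois theory.

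\section{o-minimality.}\label{omin}

We fix an o-minimal expansion of $\RR_{an}$, to which the word `definable' refers. We use the following facts, for which see \cite{DM}. A definable set has finitely many connected components. If it is non-empty, it is a $C^2$ submanifold near some point. A definable function is continuous outside a subset of smaller dimension. In $\RR_{an}$ itself, definable functions of one variable have Puiseux expansions at infinity.

A subset of a Nash manifold is called \emph{bounded} if it is relatively compact in that manifold. It is \emph{locally definable} if its intersection with every bounded semi-algebraic open set is definable.

\begin{lem}\label{germ}
Let $\Sigma\subset G$ be locally definable, with $1\in\Sigma$. Put
$$
\Theta(\Sigma)=\{g\in G:\ g^{-1}\Sigma\text{ and }\Sigma\text{ have the same germ at }1\}\subset\Sigma .
$$

(a) The set $\Theta(\Sigma)$ is a $C^2$ submanifold. There is a Lie subalgebra $\Ft$ of $\Fg=\Lie G$ such that its tangent space at every point $g$ is $g\Ft$.

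(b) If $\xi\in\Ft$ is close to $0$ and $\sigma\in\Sigma$ is close to $1$, then $\exp(\xi)\sigma\in\Sigma$.

(c) If $O\subset G$ is a definable open set and $\Sigma\cap O$ is definable, then so is $\Theta(\Sigma)\cap O$.
\end{lem}

\begin{proof}
Write $\Theta=\Theta(\Sigma)$. For $g\in O$, membership in $\Theta$ is a first order condition involving only $\Sigma\cap O$ and a neighbourhood of $1$ in $\Sigma$. This gives (c).

Let $g\in\Theta$. For $u$ near $1$, the sets $u^{-1}g^{-1}\Sigma$ and $u^{-1}\Sigma$ have the same germ at $1$. Hence $g^{-1}\Theta$ and $\Theta$ agree near $1$. As $\Theta$ is a $C^2$ submanifold near one of its points, it is so near all of them, and $T_g\Theta=g\Ft$ with $\Ft=T_1\Theta$. The left invariant vector fields given by $\Ft$ are tangent to $\Theta$, and so are their brackets. This proves (a).

For $g\in\Theta$, let $\epsilon(g)$ be the largest radius, at most $1$, of an open ball around $1$ on which $g^{-1}\Sigma$ and $\Sigma$ agree. This function is positive and locally definable, so it is bounded below by a positive constant near some $g_0\in\Theta$. For small $\xi\in\Ft$ we have $g_0\exp(\xi)\in\Theta$ by (a). So $g_0\exp(\xi)\sigma\in\Sigma$ for all $\sigma\in\Sigma$ in a neighbourhood of $1$ independent of $\xi$. Since $g_0\in\Theta$, it follows that $\exp(\xi)\sigma\in\Sigma$.
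\end{proof}

\section{The setup.}\label{setup}

We will need to apply our argument to subgroups of $G$. In this section and in the proof of theorem \ref{general}, $X$ is therefore any Nash manifold with a Nash action of $G$.

\begin{defini}
A closed subset $Z\subset X$ is \emph{admissible} if it is locally definable and contains the image of every analytic arc $c\colon(-1,1)\lto X$ for which $c^{-1}Z$ has an interior point.
\end{defini}

Closed real analytic sets are admissible for $\RR_{an}$. Closed sets defined locally by functions in one of the quasianalytic Denjoy-Carleman classes of \cite{RSW} are admissible for the structure constructed there.

An admissible set satisfies the following \emph{identity principle}. If $M$ is a connected analytic manifold, $a\colon M\lto X$ is analytic and $a^{-1}Z$ has an interior point, then $a(M)\subset Z$. Indeed, using segments in convex charts one sees that the interior of $a^{-1}Z$ is closed.

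\begin{teo}\label{general}
Let $Z\subset X$ be admissible and $\Gamma$-invariant, and let $Y\subset Z$ be an irreducible semi-algebraic set. There is a closed connected subgroup $H\subset G$ with the following properties.

(a) $HY\subset Z$.

(b) $\Gamma H$ is closed in $G$, and $H$ is open in $\Gamma H$.

(c) For every compact $F\subset X$, the set $\Gamma(Y,F)$ is covered by finitely many sets $\gamma_jD_j$, where $\gamma_j\in\Gamma$ and $D_j$ is a definable subset of $H$.
\end{teo}

For a connected Lie subgroup $H$, not necessarily closed, with Lie algebra $\Fh$, we put
$$
\Sigma_H=\{g\in G:\ gHY\subset Z\}.
$$
Then $\Gamma\,\Sigma_H\,H=\Sigma_H$. For a bounded semi-algebraic open set $F\subset X$, we put
$$
G_F=\{g\in G:\ gY\cap F\neq\emptyset\}.
$$
The sets $G_F$ are open and semi-algebraic, and they exhaust $G$ as $F$ grows. In general they are unbounded.

\begin{lem}\label{def}
The set $\Sigma_H\cap G_F$ is definable. In particular $\Sigma_H$ is locally definable.
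\end{lem}

\begin{proof}
Write $Y=a(M)$, with $M$ a connected Nash manifold and $a$ a Nash map. Apply the identity principle on $H\times M$. It shows that $g\in\Sigma_H\cap G_F$ if and only if there are $m\in M$ and $0<\epsilon<1$ such that
$$
g\exp(\xi)\,a(m')\in Z\cap F
$$
for all $\xi\in\Fh$ and $m'\in M$ with $|\xi|<\epsilon$ and $|m'-m|<\epsilon$. Both $Z\cap F$ and the restriction of $\exp$ to the unit ball are definable.
\end{proof}

\section{Stabilisers of germs.}\label{stab}

We say that a connected Lie subgroup $H$ is \emph{stable} if $1\in\Sigma_H$ and if $\exp(\xi)\sigma\in\Sigma_H$ whenever $\xi\in\Fh$ is close to $0$ and $\sigma\in\Sigma_H$ is close to $1$. Applying this to $\pm\xi$, we see that $\Theta(\Sigma_H)$ then contains a neighbourhood of $1$ in $H$.

The trivial group is stable. We fix a stable $H$ of maximal dimension and write $\Sigma=\Sigma_H$ and $\Theta=\Theta(\Sigma)$.

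\begin{lem}\label{tangent}
The Lie algebra $\Ft=T_1\Theta$ is equal to $\Fh$.
\end{lem}

\begin{proof}
We have just seen that $\Fh\subset\Ft$. It is enough to show that the connected Lie subgroup $H'$ with Lie algebra $\Ft$ is stable.

A neighbourhood of $1$ in $H'$ lies in $\Theta\subset\Sigma$, so $H'Y\subset Z$ by the identity principle. Let $\sigma\in\Sigma_{H'}$ be close to $1$ and let $\xi,\eta\in\Ft$ be small. Then $\sigma\exp(\eta)$ lies in $\Sigma_{H'}\subset\Sigma$ and is close to $1$. By lemma \ref{germ} (b),
$$
\exp(\xi)\,\sigma\exp(\eta)\,Y\subset Z .
$$
This holds for all small $\eta$, so the identity principle gives $\exp(\xi)\sigma\in\Sigma_{H'}$.
\end{proof}

\begin{lem}\label{cosets}
The set $\Theta$ is a closed submanifold of $G$ containing $\Gamma$. Its connected components are cosets $gH$.
\end{lem}

\begin{proof}
As $\Gamma\Sigma=\Sigma$, we have $\Gamma\subset\Theta$. For $h\in H$ near $1$, the set $h^{-1}\Sigma h=h^{-1}\Sigma$ has the same germ at $1$ as $\Sigma$. The elements which preserve this germ by conjugation form a group, and this group therefore contains $H$. For $g\in\Theta$ and $h\in H$ we have
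$$
(gh)^{-1}\Sigma=h^{-1}(g^{-1}\Sigma)h ,
$$
so $gh\in\Theta$. Hence $\Theta H=\Theta$.

Let $g\in G$ be arbitrary. Consider the chart $(\mu,\eta)\mapsto g\exp(\mu)\exp(\eta)$, where $\eta$ varies in a small ball $B_0\subset\Fh$ and $\mu$ in a small ball of a complement of $\Fh$. In this chart $\Theta$ is a product $A_0\times B_0$ with $A_0$ definable. By lemma \ref{tangent} we have $\dim\Theta=\dim\Fh$, so $A_0$ is finite. Thus $\Theta$ is closed and each coset of $H$ in $\Theta$ is open in $\Theta$.
\end{proof}

\begin{proof}[Proof of theorem \ref{general}]
Part (a) holds because $H$ is stable. By lemma \ref{cosets}, $H$ and $\Gamma H$ are unions of components of a closed submanifold. So $H$ is closed and (b) holds.

For (c) we may replace $F$ by a larger bounded semi-algebraic open set. Then
$$
\Gamma(Y,F)=\Gamma\cap G_F\subset\Theta\cap G_F .
$$
The last set is definable by lemmas \ref{def} and \ref{germ} (c). It has finitely many connected components. Each of them is definable and lies in one coset of $H$.
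\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
The first assertion is theorem \ref{general} for $Z=\pi^{-1}V$.

If $V$ is compact, then $Z\subset\Gamma F$ for some compact $F$. For $x\in Y$ we have $\Gamma Hx\subset\Gamma F$, and the map $g\mapsto gx$ is proper. So the closed subset $\Gamma\backslash\Gamma H$ of $\Gamma\backslash G$ is compact. It is homeomorphic to $(\Gamma\cap H)\backslash H$ because $H$ is open in $\Gamma H$.

Each point of $Y$ is sent into $F$ by an element of $\Gamma(Y,F)$. Hence $Y\subset HF'$, where $F'=\bigcup_j\gamma_j^{-1}F$. We take $B=F'\cap\ol{HY}$.
\end{proof}

\begin{exe}\label{lam}
Let $S$ be a closed hyperbolic surface, $V$ a minimal geodesic lamination with no closed leaf, and $Y$ a lift of a leaf. Like any closed set, $V$ is the zero set of a $C^\infty$ function. The path components of $\pi^{-1}V$ are its leaves, so a connected group $H$ with $HY\subset\pi^{-1}V$ preserves $Y$. Then $\Gamma\cap H$ is trivial, and $Y$ is not proper modulo $\Gamma\cap H$.
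\end{exe}

\section{Arithmetic groups.}\label{s.arith}

In this section we prove theorem \ref{arith}. We work in the structure $\RR_{an}$.

If $Y$ is proper modulo two subgroups, it is proper modulo their intersection and modulo their subgroups of finite index. Hence $\bQ$ exists. Put $\Gamma_Q=\Gamma\cap Q$.

\subsection{Proof of (a).}

Apply theorem \ref{general} to the action of $Q$ on $X$ and to the subgroup $\Gamma_Q$. We obtain $H\subset Q$ with $HY\subset\pi^{-1}V$. If $\Gamma(Y,F)\subset\bigcup_i\gamma_i\Gamma_Q$, then
\begin{equation}\label{trans}
\Gamma(Y,F)\subset\bigcup_i\gamma_i\,\Gamma_Q(Y,\gamma_i^{-1}F).
\end{equation}
So $Y$ is proper modulo $\Gamma\cap H$.

By minimality of $\bQ$, the group $\Gamma\cap H$ is Zariski dense in $\bQ$. Therefore $[\Fq,\Fq]=[\Fh,\Fh]$ (\cite{Bo2}, 7.9). So $H$ contains $[Q,Q]$ and is normal in $Q$.

A $\QQ$-character takes only the values $\pm1$ on an arithmetic group, so $\bQ$ has no non-trivial $\QQ$-character. By the theorem of Borel and Harish-Chandra, $\Gamma_Q$ is a lattice in $Q$. As $H$ is normal and $\Gamma_QH$ is closed, $\Gamma\cap H$ is a lattice in $H$, and this implies that $\Gamma H$ is closed in $G$ (\cite{Ra}, theorem 1.13 and its proof).

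\subsection{Tori.}

For a torus $\bA$ with cocharacter group $X_*$, we identify $\Lie\bA(\CC)$ with $X_*\otimes\CC$.

\begin{lem}\label{tori}
Assume {\rm (L)}. Let $\bA$ be a $\QQ$-torus and $\Lambda\subset\bA(\QQ)$ a discrete subgroup of $A$. Let $\Fb\subset\Lie A$ be a subspace spanned by elements of $\exp^{-1}\Lambda$. If the Galois conjugates of the cocharacters lying in $\Fb$ span $X_*\otimes\QQ$, then $\Fb=\Lie A$.
\end{lem}

\begin{proof}
Let $K_0\subset\CC$ be a Galois number field splitting $\bA$, and let $\cL\subset\CC$ be the $\QQ$-span of all logarithms of elements of $K_0^*$. The lattice $\Fb\cap\exp^{-1}\Lambda$ of $\Fb$ lies in $X_*\otimes\cL$.

Taking real parts corresponds to dividing $A$ by its maximal compact subgroup. So it maps this lattice onto a discrete group, with kernel contained in $2\pi iX_*\otimes\QQ$. We can therefore choose a basis $w_1,\dots,w_k$ of the lattice such that $w_j=2\pi i\,m_j$ with $m_j\in X_*\otimes\QQ$ for $j\leq a$, and such that the $p_j=\operatorname{Re}w_j$ for $j>a$ are linearly independent over $\RR$. Complex conjugation, acting on $X_*$, fixes the $p_j$ and changes the sign of the $m_j$. Hence the $m_j$ and the $p_j$ span a subspace $E\subset X_*\otimes\RR$ of dimension $k$.

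Let $\lambda\in X_*\cap\Fb$ and $\sigma\in{\rm Gal}(K_0/\QQ)$. It is enough to show that $\sigma\lambda\in E$. We have $\lambda\wedge w_1\wedge\dots\wedge w_k=0$. By (L), every $\QQ$-linear map $\phi\colon\cL\lto\RR$ extends to a ring homomorphism on $\QQ[\cL]$, so
\begin{equation}\label{wedge}
\lambda\wedge\phi(w_1)\wedge\dots\wedge\phi(w_k)=0 .
\end{equation}
For $t\in\RR$ define $\phi_t(\log\alpha)=\log|\alpha|+t\log|\sigma^{-1}\alpha|$. Then $\phi_t(2\pi i)=0$. As $\exp w_j\in\bA(\QQ)$, we have $\phi_t(w_j)=(1+t\sigma)p_j$ for $j>a$. Choose $\phi'$ with $\phi'(2\pi i)=1$. Apply (\ref{wedge}) to $\phi_t+\epsilon\phi'$, divide by $\epsilon^a$ and let $\epsilon\to0$. This gives
$$
\lambda\wedge m_1\wedge\dots\wedge m_a\wedge(1+t\sigma)p_{a+1}\wedge\dots\wedge(1+t\sigma)p_k=0 .
$$
For small $t$ the last $k$ vectors are independent. So $\lambda=m(t)+(1+t\sigma)p(t)$, where $m(t)$ and $p(t)$ are analytic functions with values in the span of the $m_j$ and of the $p_j$ respectively. As $\lambda$ is fixed by complex conjugation, $p(0)=\lambda$. Differentiating at $t=0$, we find $\sigma\lambda=-m'(0)-p'(0)\in E$.
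\end{proof}

\subsection{Proof of (b) and (c).}

Write $\bA=\bQ/[\bQ,\bQ]=\bA_s\times\bA_u$, the product of a torus and a vector group. The image $\Lambda$ of $\Gamma_Q$ is an arithmetic cocompact lattice in $A$. Let $\Fb\subset\Lie A$ be the image of $\Fh$. Since $\Gamma\cap H$ is a lattice in $H$, the space $\Fb$ is the Lie algebra of a closed subtorus of $\Lambda\backslash A$. We have to prove that $\Fb=\Lie A$.

Let $\bA'$ be the smallest $\QQ$-subgroup of $\bA$ whose Lie algebra contains $\Fb\cap\Lie A_u$ and all cocharacters of $\bA_s$ lying in $\Fb$. We claim that every definable set $D\subset H$ has bounded image in $(\bA/\bA')(\RR)$.

If not, there is a continuous definable curve $d(t)\in D$, $t\to\infty$, whose image is unbounded. Its image in $A$ lifts to a path in $\Fb$. By the Puiseux expansions this path has the form
$$
(\log t)\,\lambda+\sum_i t^{q_i}u_i+O(1).
$$
Here $\lambda$ is a rational multiple of a cocharacter, $u_i\in\Lie A_u$, and the $q_i$ are finitely many distinct positive rationals. The terms have different orders of growth, so $\lambda$ and the $u_i$ lie in $\Fb$. They then lie in $\Lie A'$, which is a contradiction. The claim is proved.

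The image of $\Gamma_Q$ in $(\bA/\bA')(\RR)$ is discrete, so $\Gamma\cap D$ has finite image there. By theorem \ref{general} (c) and (\ref{trans}), $Y$ is proper modulo the intersection of $\Gamma$ with the preimage of $\bA'$. Minimality of $\bQ$ gives $\bA'=\bA$.

In particular $\Fb\cap\Lie A_u$ lies in no proper rational subspace of $\Lie A_u$. By Kronecker's theorem, $\Fb\supset\Lie A_u$. This proves (b) if $\bA_s$ is trivial. In general we apply lemma \ref{tori} to $\bA/\bA_u$.

For (c), put $Y_0=Y$ and $Y_{n+1}=Q_{Y_n}Y_n$. These are irreducible semi-algebraic sets, and they lie in $\pi^{-1}V$ by (b). The groups $Q_{Y_n}$ increase, so $Q_{Y_{n+1}}=Q_{Y_n}$ for some $n$. Then $Y_{n+1}$ is proper modulo a group which preserves it, and its closure has the required property. \qed

\begin{exe}\label{four}
Let $X=\HH\times\HH\times\HH$ and $\Gamma=\Gamma_1\times\Gamma_2\times\Gamma_3$, where $\Gamma_j$ is a cocompact Fuchsian group containing $z\mapsto e^{\ell_j}z$. Suppose that
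\begin{equation}\label{rel}
\ell_1^{-1}+\ell_2^{-1}=\ell_3^{-1},\qquad \ell_1/\ell_2\notin\QQ .
\end{equation}
Such groups exist, since every positive number is the length of a closed geodesic on some closed hyperbolic surface. The plane
$$
P=\{(ie^{s_1},ie^{s_2},ie^{s_3}):\ s_1/\ell_1+s_2/\ell_2=s_3/\ell_3\}
$$
has for image an immersed compact torus $V$. The line $Y=\{s_1=s_2=s_3\}\subset P$ is semi-algebraic and has dense image in $V$. As $\ell_3/\ell_1$ is irrational, $P$ contains no semi-algebraic surface. So no semi-algebraic set between $Y$ and $\pi^{-1}V$ has closed image.

Thus the conclusion of (c) fails for this lattice. For products of compact Shimura curves, the same conclusion implies that lengths of closed geodesics never satisfy (\ref{rel}). These lengths are logarithms of algebraic numbers, and the relation reads $(\ell_1-\ell_3)(\ell_2-\ell_3)=\ell_3^2$. Excluding it is a case of the four exponentials conjecture.
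\end{exe}

\section{Algebraic curves near the boundary.}\label{curves}

In this section and the next, $\bG$ is the adjoint group of a Shimura datum and $\Gamma$ is a neat arithmetic subgroup. We use the Harish-Chandra realisation $X\subset\CC^N$, which is the open unit ball of a norm. `Bounded' still means relatively compact in $X$. The irreducible algebraic subvarieties of $X$ are the irreducible closed complex analytic subsets which are semi-algebraic (\cite{KUY}, appendix B).

\subsection{Hodge norms.}

For $x\in X$, let $\Fg=\Fk_x\oplus\Fp_x$ be the Cartan decomposition and let $J$ be the complex structure on $\Fp_x=T_xX$. Every real algebraic representation $E$ of $\bG$ has Euclidean norms $\|\cdot\|_x$ such that $\|gw\|_{gx}=\|w\|_x$ and such that $\Fp_x$ acts by symmetric operators. They are semi-algebraic in $x$. On $\Fg$ we take the norms given by the Killing form and the Cartan involution. Their Gram matrix is a rational function of $x$ and $\ol x$, regular on $X$.

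Let $w\neq0$ and $\xi\in\Fp_x$. Along the geodesic $\exp(s\xi)x$, the function $\|w\|^2$ equals $\|\exp(-s\xi)w\|_x^2$. This is a positive combination of real exponentials, with second derivative $4\|\xi w\|_x^2$ at $s=0$. So $\log\|w\|$ is convex, hence plurisubharmonic. Moreover the Levi form of $\|w\|^2$ at $\xi$ is a positive multiple of $\|\xi w\|_x^2+\|(J\xi)w\|_x^2$. Writing $G_w$ for the stabiliser of $w$, we obtain:

\begin{lem}\label{levi}
If $\|w\|$ is constant on a complex submanifold $M\subset X$, then $T_xM\subset\Fp_x\cap\Lie G_w$ for all $x\in M$.
\end{lem}

\subsection{Rescaling.}

An irreducible algebraic curve in $X$ is the image of a map $\nu\colon\Omega\lto X$. Here $\nu$ is the normalisation of a projective curve and $\Omega$ is a connected component of $\nu^{-1}X$.

The boundary $\partial\Omega$ is semi-algebraic. By the maximum principle for the norm defining $X$, it is non-empty, it has no isolated point, and $\Omega$ does not lie on both sides of a boundary arc. So near all but finitely many $b\in\partial\Omega$, the map $\nu$ is an embedding and there is a holomorphic coordinate $z=t+iy$ in which $\Omega=\{y>0\}$. A continuous semi-algebraic function $\Omega\lto[0,\infty)$ has a limit in $[0,\infty]$ at all but finitely many boundary points.

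\begin{lem}[Chan-Mok]\label{CM}
The following holds for all but finitely many $b\in\partial\Omega$. Let $z_n=t_n+iy_n\in\Omega$ tend to $b$, and let $g_n\in G$ be such that $g_n\nu(z_n)$ is bounded. Then a subsequence of the maps
$$
\nu_n(\zeta)=g_n\,\nu(t_n+y_n\zeta)
$$
converges locally uniformly to a holomorphic totally geodesic embedding $\nu_\infty\colon\HH\lto X$.
\end{lem}

\begin{proof}
Near a general $b$, the pull-back of the Bergman form is a positive multiple of the Poincar\'e form plus a form which is smooth across the boundary (\cite{UY}, lemma 2.8). So a subsequence converges to a holomorphic map which is an isometric immersion up to a constant factor. By \cite{CM}, theorem 1.1, the norm of the second fundamental form of $\nu$ tends to zero at a general boundary point. This norm is semi-algebraic, so there are only finitely many exceptions. Hence the limit is totally geodesic.
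\end{proof}

\subsection{Non-divergence.}

The next lemma is obvious when $S$ is compact.

\begin{lem}\label{nondiv}
For every arc $I\subset\partial\Omega$ there is a sequence $z_n\in\Omega$, tending to a point of $I$, such that $\pi(\nu(z_n))$ stays in a compact subset of $S$.
\end{lem}

We use two published results. A function $p$ on an interval is called $(C,\alpha)$-good if, for every subinterval $B$ and every $\epsilon>0$, the set $\{t\in B:|p(t)|<\epsilon\sup_B|p|\}$ has measure at most $C\epsilon^\alpha|B|$.

\begin{itemize}
\item (\cite{BKM}, proposition 3.4.) Consider a compact family of $C^m$ functions, each of which has a non-zero derivative of order at most $m$ at $t_0$. Then all its members are $(C,\alpha)$-good on one neighbourhood of $t_0$, with the same $C$ and $\alpha$.
\item (\cite{KM}, theorem 5.2.) Given $k,C,\alpha,r_0>0$, there is $\epsilon>0$ with the following property. Let $B$ be an interval and let $|\cdot|_t$ be a continuous family of Euclidean norms on $\RR^k$, for $t$ in the concentric interval $3^kB$. Suppose that for every non-zero decomposable $v\in\bigwedge\ZZ^k$, the function $|v|_t$ is $(C,\alpha)$-good on $3^kB$ and $\sup_B|v|_t\geq r_0$. Then there is $t\in B$ such that $|v|_t\geq\epsilon$ for all non-zero $v\in\ZZ^k$.
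\end{itemize}

\begin{proof}
Let $\Fg_\ZZ\cong\ZZ^k$ be a $\Gamma$-stable lattice in $\Fg_\QQ$. By Mahler's criterion (\cite{Bo1}, \S8), the set of $x$ for which all non-zero vectors of $\Fg_\ZZ$ have norm at least $\epsilon$ has compact image in $S$. It is therefore enough to check the two hypotheses above for the norms $\|\cdot\|_{\nu(t+iy)}$, on a fixed closed interval $B\subset I$ and uniformly for small $y>0$.

Near a general point $t_0\in I$, the denominator of the Gram matrix restricted to the curve is a power of $y$ times a unit. So for some integer $s$, the functions $y^s\|v\|^2_{\nu(t+iy)}$ with $v\in\bigwedge\Fg$ are linear combinations of finitely many functions $f_j(t,y)$ analytic near $(t_0,0)$.

Choose a maximal subfamily $f_1,\dots,f_m$ whose Wronskian with respect to $t$ is not identically zero. For small $y>0$, it gives a basis of the span of all the $f_j(\cdot,y)$. If a non-trivial combination $\sum_{j\leq m}c_jf_j$ vanishes on $y=0$, replace one of the functions occurring in it by $y^{-1}\sum c_jf_j$. This lowers the order of vanishing of the Wronskian along $y=0$ and does not change the span for $y>0$. After finitely many steps, and after moving $t_0$, the Wronskian is non-zero at $(t_0,0)$.

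Now apply the first result to the functions $\sum c_jf_j(\cdot,y)$ with $\sum c_j^2=1$ and $0\leq y\leq y_0$, for a small $y_0$. Goodness is preserved by scaling and, with another exponent, by square roots. This gives the first hypothesis for a small interval $B$ around $t_0$.

For the second, let $v\in\bigwedge\Fg$ be a unit vector for a fixed norm, and put $u(z)=\log\|v\|_{\nu(z)}$. Let $R_y=B\times(y,y_0)$ and let $z_0$ be the centre of $R_0$. The function $u$ is subharmonic. There is $C_1$, independent of $v$, such that
$$
u(z_0)\geq-C_1,\qquad u(z)\leq C_1\log(1/\operatorname{Im}z)\quad\text{on }R_0 .
$$
For $y<y_0/4$, consider the harmonic measure of $R_y$ seen from $z_0$. The mass of the lower side is bounded below independently of $y$. On the other three sides the measure is dominated by that of $R_0$, which has bounded density. So the integral of $u$ over these three sides is bounded above independently of $v$ and $y$. The sub-mean value inequality now gives $\sup_{t\in B}u(t+iy)\geq-C_2$, with $C_2$ independent of $v$ and $y$. The second hypothesis follows, because the fixed norm is bounded below on non-zero integral vectors.
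\end{proof}

\subsection{A maximum principle.}

\begin{prop}\label{const}
Let $w\in E$ be non-zero and let $Y\subset X$ be an irreducible algebraic subvariety. Suppose that:

(i) $Y$ is preserved by every connected subgroup of $G_w$ with Lie algebra $\mathfrak{sl}_2(\RR)$;

(ii) for every algebraic curve $\nu\colon\Omega\lto Y$ and every arc $I\subset\partial\Omega$, there are $z_n\in\Omega$ tending to a point of $I$ and $g_n\in G_w$ such that $g_n\nu(z_n)$ is bounded.

Then $f(x)=\|w\|_x^2$ is constant on $Y$.
\end{prop}

\begin{proof}
We argue by induction on $\dim Y$, for all $E$ and $w$ at once. There is nothing to prove for a point. Let $c=\inf_Yf$. The hypotheses and the number $c$ do not change when $Y$ is translated by an element of $G_w$.

Let $\nu\colon\Omega\lto Y$ be an algebraic curve. Let $I$ be a closed arc of $\partial\Omega$ at all points of which lemma \ref{CM} applies and $f\circ\nu$ has a limit. Take $z_n\to b\in I$ and $g_n$ as in (ii). The main point is to show that the limit of $f\circ\nu$ at $b$ is $c$.

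\smallskip
\emph{Step 1: a retraction.} Let $D=\nu_\infty(\HH)$ be the disc given by lemma \ref{CM}, and put $x_0=\nu_\infty(i)$. As $f$ is $G_w$-invariant, it is constant on $D$, equal to the limit of $f\circ\nu$ at $b$. By lemma \ref{levi}, the algebra $\Fs\cong\mathfrak{sl}_2(\RR)$ generated by $T_{x_0}D$ lies in $\Lie G_w$.

Use Harish-Chandra coordinates centred at $x_0$, so that $X\subset\Fp^+$. As $\Fp^+$ is commutative, it is killed by the line $\Fs_\CC\cap\Fp^+$, so it is spanned by highest weight vectors for $\Fs_\CC$. Hence there are a generator $\kappa$ of $\Fs\cap\Fk_{x_0}$ and linear coordinates in which $\exp(\theta\kappa)$ acts by
$$
\tau\cdot(x_1,\dots,x_N)=(\tau^{k_1}x_1,\dots,\tau^{k_N}x_N),\qquad\tau=e^{i\theta},
$$
with integers $k_j\geq0$. This formula makes sense for $|\tau|\leq1$, and it then maps $X$ into $X$ by the maximum principle. For $\tau=0$ it defines a linear retraction $\rho$ of $X$ onto the fixed locus $X_0$ of the circle.

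Put $Y_n=g_nY$ and let $x\in Y_n$. By (i) we have $\tau\cdot x\in Y_n$ for $|\tau|=1$, hence for $|\tau|\leq1$ by analytic continuation. The function $f$ is plurisubharmonic and invariant under the circle, so $f(\rho(x))\leq f(x)$. Therefore $Y_n'=Y_n\cap X_0$ is equal to $\rho(Y_n)$ and is an irreducible algebraic subvariety, and
\begin{equation}\label{inf}
\inf_{Y_n'}f=c .
\end{equation}
As $D\not\subset X_0$, we have $Y_n\not\subset X_0$ for large $n$, and so $\dim Y_n'<\dim Y$.

\smallskip
\emph{Step 2: the induction.} Fix a large $n$. We check the hypotheses for $Y_n'$ and the vector $w'=(w,\kappa)\in E\oplus\Fg$. Condition (i) holds because $G_{w'}\subset G_w$ and $G_{w'}$ preserves $X_0$.

For (ii), let $x_j\in Y_n'$ and $h_j\in G_w$ be such that $h_jx_j$ is bounded. For $x\in X_0$ we have $\kappa\in\Fk_x$, so $\|\kappa\|_x$ is constant on $X_0$. Since $\|\Ad(h_j)\kappa\|_{h_jx_j}=\|\kappa\|_{x_j}$, the sequence $\Ad(h_j)\kappa$ is bounded in $\Fg$. Now $\kappa$ is a semisimple element of $\Lie G_w$, so its $G_w$-orbit is closed (\cite{Bo2}, 9.2). We can therefore write $h_j=b_jh_j'$, with $b_j$ bounded and $h_j'\in G_{w'}$. Then $h_j'x_j$ is bounded. Thus (ii) for $(Y_n,w)$ implies (ii) for $(Y_n',w')$.

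By induction, $f+\|\kappa\|^2$ is constant on $Y_n'$. By (\ref{inf}), $f=c$ on $Y_n'$. The points $\rho(\nu_n(i))\in Y_n'$ tend to $\rho(x_0)=x_0$. Hence $f(x_0)=c$, as we wanted.

\smallskip
\emph{Step 3: conclusion.} The points $b$ obtained in this way are dense in $\partial\Omega$. So $c>0$, and the subharmonic function $u=\log(f\circ\nu/c)$ tends to $0$ at all boundary points outside a finite set. Remove from $\Omega$ the discs of radius $r$ around the points of this finite set.

On the new part of the boundary we have $u\leq C\log(1/r)$. Indeed, the supremum of $f\circ\nu$ there is a finite semi-algebraic function of $r$. An arc of $\partial\Omega$ issues from each of the exceptional points, so by Beurling's estimate the new part has harmonic measure $O(r^{1/2})$, seen from any fixed point. Letting $r\to0$ gives $u\leq0$.

Thus $f=c$ on every algebraic curve in $Y$. These curves cover a dense subset of $Y$.
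\end{proof}

\section{End of the proof of theorem \ref{shimura}.}\label{end}

The statement is not affected by passing to the adjoint group and to a neat subgroup. Let $Y$ be a maximal irreducible algebraic subvariety of $Z=\pi^{-1}V$, and let $\widehat Y$ be its Zariski closure in the compact dual of $X$.

The complement in $Y$ of the singular locus of $\widehat Y$ is a connected Nash manifold $Y^\circ$, dense in $Y$. Apply theorem \ref{arith} (a) to $Y^\circ$ and put $\bL=[\bQ,\bQ]$. Then $LY\subset Z$ and $Y$ is proper modulo $\Gamma\cap Q$.

\begin{lem}\label{LY}
The group $L$ preserves $Y$.
\end{lem}

\begin{proof}
Let $Y_1$ be the Zariski closure of $\bL(\CC)\widehat Y$, which is irreducible. Let $O$ be a small connected neighbourhood in $\bL(\CC)\times Y^\circ$ of a point $(1,x)$, and let $\mu\colon O\lto X$ be the action map. The complex analytic set $\mu^{-1}Z$ contains $O\cap(L\times Y^\circ)$, so it is all of $O$.

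The set $\mu(O)$ lies in one analytic component $Y'$ of $Y_1\cap X$. It contains an open subset of $Y'$, because $\bL(\CC)\times\widehat Y\lto Y_1$ is dominant. Hence $Y\subset Y'\subset Z$, and $Y'=Y$ by maximality. So the elements of $L$ close to $1$ preserve $Y$, and they generate $L$.
\end{proof}

By Chevalley's theorem, $\bQ$ is the stabiliser of a rational line in a rational representation of $\bG$. We saw that $\bQ$ has no non-trivial $\QQ$-character, so it is the stabiliser of a generator $w$ of this line.

Condition (i) of proposition \ref{const} holds by lemma \ref{LY}. For (ii), lemma \ref{nondiv} provides points $z_n$ and elements $\gamma_n\in\Gamma$ such that $\gamma_n\nu(z_n)$ lies in a compact set $F$. Then $\gamma_n\in\Gamma(Y,F)$. Along a subsequence we have $\gamma_n=\gamma g_n$, with $\gamma$ fixed and $g_n\in\Gamma\cap Q$, and $g_n\nu(z_n)$ is bounded.

So $\|w\|$ is constant on $Y$. By lemma \ref{levi}, $T_xY\subset\Fq\cap\Fp_x$ for all $x\in Y^\circ$.

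Let $\Fs\subset\Fq$ be the Lie algebra generated by $T_xY$. It is stable under the circle defining the complex structure at $x$, hence under the Cartan involution, and so it is reductive. Its centre meets $\Fp_x$ in a commutative $J$-stable subspace. This subspace is zero, because $[\xi,J\xi]\neq0$ for $\xi\neq0$. Therefore
$$
T_xY\subset[\Fs,\Fs]\subset\Lie L .
$$
By lemma \ref{LY}, every geodesic tangent to $Y^\circ$ lies in $Y$. So $Y$ is a totally geodesic complex submanifold, and $L$ contains its transvections.

The group $L$ thus maps onto the neutral component of the isometry group of $Y$, with compact kernel. Hence $(\Gamma\cap L)\backslash Y$ is an arithmetic quotient of a hermitian symmetric domain. It is an algebraic variety \cite{BB}, and its map to $S$ is algebraic \cite{Bo3}. The Zariski closure $V'$ of $\pi(Y)$ therefore has dimension $\dim Y$. So $Y$ is a component of $\pi^{-1}V'$, and $\pi(Y)=V'$ is a totally geodesic subvariety. It is weakly special by \cite{Moo}, theorem 4.3.

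Finally, components of preimages of weakly special subvarieties are algebraic. It follows that the maximal objects on the two sides correspond. \qed

\section{Atypical intersections.}\label{atyp}

We return to the general notations of the introduction and prove theorem \ref{AS}.

Let $\cB$ be the algebra of functions on $G\times G$ generated by the Nash functions of the first variable and the left $\Gamma$-invariant analytic functions of the second. It is stable under left invariant vector fields. If $F\subset G$ is bounded and semi-algebraic, the elements of $\cB$ are definable in $\RR_{an}$ on $G\times F$. We let $\Gamma$ act on $G\times G$ through the second factor.

Let $U'$ be a connected component of the pull-back of $G\lto X$ to $U$. It maps onto $U$ and has dimension $\dim U+\dim K$. We map it diagonally to $G\times G$ and call the resulting immersed manifold $\widehat U$. Let $P\subset\cB$ be the ideal of functions vanishing on $\widehat U$. A function of $\cB$ which vanishes on a non-empty open subset of $\widehat U$ belongs to $P$.

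Choose $f_1,\dots,f_r\in P$ with independent differentials at some point of $\widehat U$, with $r$ maximal. Let $\delta\notin P$ be an $r\times r$ minor of their Jacobian matrix, taken in a left invariant frame. Then
$$
M=\{f_1=\dots=f_r=0,\ \delta\neq0\}
$$
is a $\Gamma$-invariant manifold, and $M\cap\widehat U$ is dense in $\widehat U$. By Cramer's rule, its tangent spaces are spanned by vector fields $\partial_1,\dots,\partial_m$ with coefficients in $\cB$. Let $M'$ be the union of the components of $M$ which meet $\widehat U$.

\begin{lem}\label{vanish}
Every $f\in P$ vanishes on $M'$.
\end{lem}

\begin{proof}
By maximality of $r$, the form $df$ is a combination of the $df_i$ at each point of $M\cap\widehat U$. Hence $\partial_jf\in P$. By iteration, the analytic function $f|_M$ vanishes to infinite order at the points of $M\cap\widehat U$.
\end{proof}

Put $\phi(g,g')=g'g^{-1}$. The $\Fg$-valued form
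$$
\omega=\phi^{-1}d\phi=\Ad(g)\bigl(g'^{-1}dg'-g^{-1}dg\bigr)
$$
has coefficients in $\cB$. The next lemma is the argument of \cite{Ax} and \cite{BCFN}.

\begin{lem}\label{ax}
There is a connected Lie subgroup $H$ such that $\omega(TM')\subset\Fh$, $\phi(M')\subset H$ and $\dim M\geq\dim U'+\dim H$.
\end{lem}

\begin{proof}
Let $p\in M\cap\widehat U$ be a point at which the rank $s$ of the vectors $\omega(\partial_j)$ is largest. Their minors of size $s+1$ lie in $P$. By lemma \ref{vanish}, $\phi|_M$ has constant rank $s$ near $p$. So it maps a neighbourhood of $p$ onto a submanifold $N$ of dimension $s$. Since $\phi=1$ on $\widehat U$, we have $1\in N$ and $\dim M\geq\dim U'+s$.

Put $\Fh=T_1N$. At the points of $\widehat U$ near $p$ we have $\omega(\partial_j)\in\Fh$. So $\lambda(\omega(\partial_j))\in P$ for every linear form $\lambda$ vanishing on $\Fh$. By lemma \ref{vanish} again, $\omega(TM')\subset\Fh$.

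In particular $N$ is an integral manifold of the left invariant distribution defined by $\Fh$, so $\Fh$ is a Lie subalgebra. Each component of $M'$ is mapped by $\phi$ into the leaf through $1$, which is $H$.
\end{proof}

\begin{proof}[Proof of theorem \ref{AS}]
Let $F\subset G$ be a bounded semi-algebraic open set, and let $\gamma\in\Gamma$ be such that $\gamma U'$ meets $F$. By density there is $g\in U'$ with $\gamma g\in F$ and $(g,g)\in M$. The component of $M\cap(G\times F)$ containing $(g,\gamma g)$ lies in $\gamma M'$, so $\phi$ maps it into $\gamma H$. The definable set $M\cap(G\times F)$ has finitely many components. Hence only finitely many cosets $\gamma H$ occur, and $U$ is proper modulo $\Gamma\cap H$.

Let $(g,g)\in M\cap\widehat U$ and $u=gK$. The kernel of the differential of $M\lto X\times X$ at this point consists of pairs $(\xi,\xi')\in\Fk\times\Fk$ satisfying $\Ad(g)(\xi'-\xi)\in\Fh$. Its dimension is therefore at most $\dim K+\dim H-\dim Hu$. By lemma \ref{ax}, the rank is at least $\dim U+\dim Hu$. The equations of $W$ lie in $P$, so $M'$ is mapped into the preimage of $W$ by lemma \ref{vanish}. This proves the inequality for a dense set of $u\in U$. It holds for all $u$ because $\dim Hu$ is lower semicontinuous.

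For the last assertion, let $\bQ$ be the neutral component of the Zariski closure of $\Gamma\cap H$. As $\bG$ is $\QQ$-anisotropic, $\bQ$ is reductive and $\Gamma\cap Q$ is cocompact in $Q$. Choose $x\in X$ whose Cartan involution preserves $Q$. Then $X'=Qx$ is totally geodesic and has compact image in $S$, and $U$ stays at bounded distance from it. If $X'=X$, then $\Fp_x\subset\Fq$. By \cite{Bo2}, 7.9, this gives $\Fp_x\subset[\Fq,\Fq]\subset\Fh$. Then $H$ is transitive on $X$, which contradicts $\dim W<\dim U+\dim X$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, {\it Some topics in differential algebraic geometry I: analytic subgroups of algebraic groups.} Amer. J. Math. {\bf 94} (1972).

\bibitem{BB} W. Baily, A. Borel, {\it Compactification of arithmetic quotients of bounded symmetric domains.} Ann. of Math. {\bf 84} (1966).

\bibitem{BT} B. Bakker, J. Tsimerman, {\it The Ax-Schanuel conjecture for variations of Hodge structures.} Invent. Math. {\bf 217} (2019).

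\bibitem{BU} G. Baldi, E. Ullmo, {\it Special subvarieties of non-arithmetic ball quotients and Hodge theory.} Ann. of Math. {\bf 197} (2023).

\bibitem{BKM} V. Bernik, D. Kleinbock, G. Margulis, {\it Khintchine-type theorems on manifolds: the convergence case for standard and multiplicative versions.} Int. Math. Res. Not. (2001); arXiv:math/0210298.

\bibitem{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, J. Nagloo, {\it A differential approach to Ax-Schanuel, I.} arXiv:2102.03384.

\bibitem{Bo1} A. Borel, {\it Introduction aux groupes arithm\'etiques.} Hermann, 1969.

\bibitem{Bo3} A. Borel, {\it Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem.} J. Differential Geom. {\bf 6} (1972).

\bibitem{Bo2} A. Borel, {\it Linear algebraic groups.} Second edition, Springer, 1991.

\bibitem{CM} S. T. Chan, N. Mok, {\it Asymptotic total geodesy of local holomorphic curves exiting a bounded symmetric domain and applications to a uniformization problem for algebraic subsets.} J. Differential Geom. {\bf 120} (2022); arXiv:1807.07409.

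\bibitem{DM} L. van den Dries, C. Miller, {\it Geometric categories and o-minimal structures.} Duke Math. J. {\bf 84} (1996).

\bibitem{Gao} Z. Gao, {\it Towards the Andr\'e-Oort conjecture for mixed Shimura varieties: the Ax-Lindemann theorem and lower bounds for Galois orbits of special points.} J. Reine Angew. Math. {\bf 732} (2017).

\bibitem{KM} D. Kleinbock, G. Margulis, {\it Flows on homogeneous spaces and Diophantine approximation on manifolds.} Ann. of Math. {\bf 148} (1998).

\bibitem{KUY} B. Klingler, E. Ullmo, A. Yafaev, {\it The hyperbolic Ax-Lindemann-Weierstrass conjecture.} Publ. Math. IH\'ES {\bf 123} (2016).

\bibitem{LM} F. Labourie, S. Mozes, {\it The topological Ax-Lindemann theorem for the complex hyperbolic space.} arXiv:2609.06440.

\bibitem{La} W. Lawton, {\it Joint distribution of leftmost digits in positional notation and Schanuel's conjecture.} arXiv:2603.03110.

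\bibitem{Mok} N. Mok, {\it Zariski closures of images of algebraic subsets under the uniformization map on finite-volume quotients of the complex unit ball.} Compositio Math. {\bf 155} (2019).

\bibitem{MPT} N. Mok, J. Pila, J. Tsimerman, {\it Ax-Schanuel for Shimura varieties.} Ann. of Math. {\bf 189} (2019).

\bibitem{Moo} B. Moonen, {\it Linearity properties of Shimura varieties. I.} J. Algebraic Geom. {\bf 7} (1998).

\bibitem{PS} Y. Peterzil, S. Starchenko, {\it A note on o-minimal flows and the Ax-Lindemann-Weierstrass theorem for abelian varieties over $\CC$.} arXiv:1611.04673.

\bibitem{Pi} J. Pila, {\it O-minimality and the Andr\'e-Oort conjecture for $\CC^n$.} Ann. of Math. {\bf 173} (2011).

\bibitem{PT} J. Pila, J. Tsimerman, {\it Ax-Lindemann for $\mathcal A_g$.} Ann. of Math. {\bf 179} (2014).

\bibitem{Ra} M. S. Raghunathan, {\it Discrete subgroups of Lie groups.} Springer, 1972.

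\bibitem{RSW} J.-P. Rolin, P. Speissegger, A. Wilkie, {\it Quasianalytic Denjoy-Carleman classes and o-minimality.} J. Amer. Math. Soc. {\bf 16} (2003).

\bibitem{UY} E. Ullmo, A. Yafaev, {\it Hyperbolic Ax-Lindemann theorem in the cocompact case.} Duke Math. J. {\bf 163} (2014).

\bibitem{UY2} E. Ullmo, A. Yafaev, {\it Algebraic flows on Shimura varieties.} Manuscripta Math. {\bf 155} (2018); arXiv:1610.01487.

\bibitem{Ze} A. Zeghib, {\it Sur une notion d'autonomie de syst\`emes dynamiques, appliqu\'ee aux ensembles invariants des flots d'Anosov alg\'ebriques.} Ergodic Theory Dynam. Systems {\bf 15} (1995).

\end{thebibliography}

\end{document}
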